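\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Embedded minimal surfaces in $\CP^2$]{Embedded minimal surfaces of every large genus\\ in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 58E12, 53D12}

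\begin{document}
\begin{abstract}
We prove that every closed orientable surface of sufficiently large genus
embeds minimally in $\CP^2$ with the Fubini--Study metric. The surfaces are
null-homologous, have less area than a cubic curve, and are neither
holomorphic nor Lagrangian. They are obtained by reflecting a least-energy
triangle with two sides on Lagrangian real projective planes and one side on
a complex line. A zero count with Lagrangian boundary conditions shows that,
in every genus at least two, the result is an immersion with trivial normal
bundle, one complex point, and one anticomplex point. As the genus grows, the
surfaces converge to the union of a complex line and a real projective plane,
joined along a circle by Scherk's surface.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Lawson~\cite{Lawson} proved that every closed orientable surface embeds
minimally in $S^3$, and hence in $S^4$.
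Karpukhin--Kusner--McGrath--Stern~\cite{KKMS} recently did the same for
nonorientable surfaces in $S^4$. In $S^2\times S^2$, holomorphic curves of
bidegree $(2,g+1)$ realize every genus $g$. In the remaining compact simply
connected symmetric four-space, $\CP^2$, smooth algebraic curves realize only
the genera $\frac12(d-1)(d-2)$.

We study which other genera occur. Normalize the Fubini--Study metric so that
a projective line has area $\pi$. Let $u:\Sigma\to\CP^2$ be a minimal
immersion of a closed oriented surface of genus $g$, with degree $d$ and
normal bundle $N$. Suppose that $u$ is neither holomorphic nor
antiholomorphic, and let $P$ and $Q$ count its complex and anticomplex points
with multiplicity. Webster's formulas~\cite{Webster,WebsterChern} state that
\begin{equation}\label{eq:Webster}
P+Q=2g-2-\chi(N),\qquad Q-P=3d.
\end{equation}
For an embedding, $\chi(N)=d^2$, and therefore $2g-2\ge d^2+3|d|$. To our
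knowledge, no embedding of this kind was known for any $g\ge2$.

Our first result supplies all but finitely many genera.

\begin{maintheorem}\label{thm:A}
There is an integer $g_0$ such that, for every $g\ge g_0$, $\CP^2$ contains a
closed connected embedded orientable minimal surface of genus $g$. It is
null-homologous, has area less than $3\pi$, and is neither holomorphic nor
Lagrangian.
\end{maintheorem}

The integer $g_0$ comes from a compactness argument and is not explicit. For
$2\le g<g_0$ we do not prove embeddedness. The following statement, however,
holds in every genus.

\begin{maintheorem}\label{thm:B}
For every $g\ge2$, the Riemann surface $y^2=x^{2g+1}+1$ admits a conformal
minimal immersion $u_g$ into $\CP^2$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The degree of $u_g$ is zero and its area is less than $3\pi$.
\item It has exactly one complex point and one anticomplex point, each of
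multiplicity $g-1$.
\item Its normal bundle is trivial.
\end{enumerate}
\end{maintheorem}

The surfaces in Theorem~\ref{thm:A} are the images of the maps $u_g$. To
describe them for large $g$, put
$$
\Lambda=\{z_0=0\},\qquad
\mathcal R=\{[x:z:\bar z]:x\in\R,\ z\in\C\},\qquad
\Gamma=\Lambda\cap\mathcal R.
$$
The complex line $\Lambda$ and the real projective plane $\mathcal R$ have
areas $\pi$ and $2\pi$. They cross orthogonally along the closed geodesic
$\Gamma$.

\begin{maintheorem}\label{thm:C}
As $g\to\infty$, the area of $u_g$ tends to $3\pi$, and its image converges to
$\Lambda\cup\mathcal R$, smoothly and with multiplicity one away from
$\Gamma$. After dilation by $2(2g+1)/\pi$ about a point of $\Gamma$, the images
converge, up to congruence, to Scherk's singly periodic surface with
orthogonal wings.
\end{maintheorem}

Our starting point is Chen's relative version of Webster's
formula~\cite{Chen}. Chen observed that along a Lagrangian free boundary both
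type components of the differential satisfy a real boundary condition, so
that their zeros can be counted by doubling. We apply this idea to a triangle
with three Lagrangian sides. The boundary conditions force zeros at the
corners, and these zeros exhaust the count. This rules out branch points,
which energy minimization does not exclude in dimension four. We also use the
fact that symplectic area is a relative invariant for Lagrangian
boundaries~\cite[Section~3]{Chen}. It prevents a minimizing sequence from
collapsing to a constant map.

Reflection of a fundamental piece goes back to Lawson~\cite{Lawson}.
Wang~\cite{Wang} proposed polygons with sides on real planes and complex lines
as a way to construct minimal Lagrangian surfaces in $\CP^2$. Such surfaces of
higher genus were obtained by Haskins--Kapouleas~\cite{HK} and by
Heller--Ouyang--Pedit~\cite{HOP}; the latter also use a triangle quotient and
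a Scherk-type limit. Those surfaces cannot be embedded in $\CP^2$, because an
embedded orientable Lagrangian surface there is a torus. By
Luo--Ma--Yin~\cite{LMY}, a minimal one is the Clifford torus. The picture in
Theorem~\ref{thm:C} is familiar from Lawson's surfaces $\xi_{1,g}$ and from
Kapouleas's desingularizations in dimension three~\cite{Kapouleas}. Our proof
involves no gluing.

Section~\ref{sec:framework} sets up the boundary problem and the zero count.
Section~\ref{sec:minimization} produces a minimizer, and
Section~\ref{sec:complex-points} proves Theorem~\ref{thm:B}.
Section~\ref{sec:embedded} proves Theorems~\ref{thm:A} and~\ref{thm:C}.
Section~\ref{sec:examples} contains two examples.

\section{Reflections, complex tangencies, and the boundary problem}
\label{sec:framework}
Throughout Sections~\ref{sec:framework}--\ref{sec:embedded},
$$
g\ge2,\qquad n=2g+1,\qquad \delta=\frac{\pi}{2n}.
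$$
We write $\omega$ for the K\"ahler form, $e_0,e_1,e_2$ for the coordinate
points of $\CP^2$, and
$$
K_t[z]=[z_0:e^{-it}z_1:e^{it}z_2].
$$
The isometry $K_t$ moves each point by at most $|t|$.

\subsection{The reflection group}
Consider the isometric involutions
$$
\tau_A[z]=[\bar z_0:\bar z_1:\bar z_2],\quad
\tau_B[z]=[-\bar z_0:e^{-2i\delta}\bar z_1:e^{2i\delta}\bar z_2],\quad
\tau_C[z]=[z_0:e^{-2i\delta}z_2:e^{2i\delta}z_1].
$$
The first two fix the totally geodesic Lagrangian surfaces
$$
L_A=\{[x_0:x_1:x_2]:x_k\in\R\},\qquad
L_B=\{[ix_0:e^{-i\delta}x_1:e^{i\delta}x_2]:x_k\in\R\}.
$$
The third is holomorphic. It fixes the line $\ell=\{z_2=e^{2i\delta}z_1\}$ and
one further point. Put
$$
\rho=\tau_B\tau_A=K_{\pi+2\delta},\qquad
\iota=\tau_C\tau_B:[z]\longmapsto[-\bar z_0:\bar z_2:\bar z_1].
$$
Since $\pi+2\delta=2\pi(g+1)/n$, the map $\rho$ has order $n$. Its fixed points
are $e_0,e_1,e_2$. The involution $\iota$ commutes with $\tau_A$ and $\tau_B$
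and exchanges $e_1$ and $e_2$. Hence $G=\langle\tau_A,\tau_B,\tau_C\rangle$ is
the product of a dihedral group of order $2n$ with $\langle\iota\rangle$. The
element $\tau_C\tau_A=\iota\rho$ has order $2n$, and there is a homomorphism
$G\to\{\pm1\}$ taking each generator to $-1$. Both $\iota$ and $K_\pi$ commute
with $G$.

Let $T$ be the hyperbolic triangle with sides $A,B,C$ and angles
$$
\frac{\pi}{2n}\ \text{ at }p_0=A\cap C,\qquad
\frac{\pi}{n}\ \text{ at }p_1=A\cap B,\qquad
\frac{\pi}{2}\ \text{ at }p_*=B\cap C.
$$
Glue $4n$ copies of $T$, indexed by $G$, so that $\tau_A,\tau_B,\tau_C$ act as
the reflections in the corresponding sides. The result is a closed connected
Riemann surface $\Sigma$ with $\chi(\Sigma)=3-n$, hence of genus $g$. The
generators of $G$ reverse its orientation. The fixed points of $\rho$ on
$\Sigma$ are $p_0$, $p_1$, and $p_2=\iota p_1$. Those of $\iota$ are $p_0$ and
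the $n$ points in the orbit of $p_*$. Thus $\iota$ is a hyperelliptic
involution and $\Sigma$ is the curve $y^2=x^n+1$.

We identify $T\setminus\{p_0,p_1\}$ conformally with the strip
$S=\{\zeta=s+it:0\le t\le1\}$ so that
$$
A=\{t=0\},\qquad B=\{t=1,\ s\le0\},\qquad C=\{t=1,\ s\ge0\}.
$$
Then $p_0$ lies at $s=+\infty$, $p_1$ lies at $s=-\infty$, and $p_*=i$. The
copies of $\{s>0\}$ around $p_0$, together with $p_0$, form a unit disk $D_0$
with coordinate $\eta=e^{-\delta\zeta}$. Likewise, the copies of $\{s<0\}$
around $p_1$ form a unit disk $D_1$ with coordinate $\xi=e^{2\delta\zeta}$. Put
$D_2=\iota D_1$. The closures of the three disks cover $\Sigma$.

A continuous $G$-equivariant map $u:\Sigma\to\CP^2$ satisfies
\begin{equation}\label{eq:vertices}
u(p_0)=e_0,\qquad u(p_1)\in\{e_0,e_1,e_2\},
\end{equation}
and, since $u(C)$ is connected and contains $e_0$,
\begin{equation}\label{eq:sides}
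u(A)\subset L_A,\qquad u(B)\subset L_B,\qquad u(C)\subset\ell.
\end{equation}
Conversely, every continuous map on $T$ satisfying \eqref{eq:sides} extends
equivariantly to $\Sigma$.

\subsection{Differential components}
Let $u:\Sigma\to\CP^2$ be harmonic. In a holomorphic coordinate $\xi$, write
$u_\xi=\Phi+\Psi$, where $\Phi$ has type $(1,0)$ and $\Psi$ has type $(0,1)$.
These are local holomorphic sections of $u^*T^{1,0}\CP^2$ and
$u^*T^{0,1}\CP^2$. If $u$ is weakly conformal, its branch points are their
common zeros. For a conformal immersion, the complex points are the zeros of
$\Psi$ and the anticomplex points are the zeros of $\Phi$, with the
corresponding multiplicities.

The energy $E(u)=\frac12\int|du|^2$ is the sum of the $\partial$-energy $E'(u)$
and the $\bar\partial$-energy $E''(u)$, and $E'(u)-E''(u)=\int u^*\omega$. With
$(\cdot,\cdot)$ the complex-bilinear extension of the metric, put
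$$
q_2=(\Phi,\Psi)\,d\xi^2,\qquad q_3=(\nabla_\xi\Phi,\Psi)\,d\xi^3.
$$
We use the following classical facts; see \cite{CW,EW} and
\cite[Section~2.2]{HOP}.

\begin{lemma}\label{lem:classical}
The differential $q_2$ is holomorphic, and it vanishes identically if and only
if $u$ is weakly conformal. In that case $q_3$ is a holomorphic cubic
differential. If $q_2\equiv0$, $q_3\equiv0$, and $u$ is neither holomorphic nor
antiholomorphic, then the $\bar\partial$-transform of $u$ is a holomorphic map
$\Sigma\to\CP^2$ of area $E''(u)$.
\end{lemma}

Suppose that $q_2\equiv0$, and write $\Phi=\xi^a\Phi_0$ and $\Psi=\xi^b\Psi_0$
with $\Phi_0(0),\Psi_0(0)\ne0$. Then $(\Phi_0,\Psi_0)=0$, so
$q_3=\xi^{a+b}(\nabla_\xi\Phi_0,\Psi_0)\,d\xi^3$. At every point, therefore,
\begin{equation}\label{eq:orders}
\ord\Phi+\ord\Psi\le\ord q_3.
\end{equation}

\subsection{Boundary conditions and the zero count}
The union $T'=T\cup\tau_CT$ is a triangle with vertices $p_0,p_1,p_2$ and all
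angles equal to $\pi/n$. An equivariant map takes its three sides into the
Lagrangian surfaces $L_A$, $L_B$, and $\tau_CL_A=K_{2\delta}L_A$. For such a
surface $L$, let $F=\{V-iJV:V\in TL\}$. The next observation is
\cite[Lemma~2.2]{Chen}.

\begin{lemma}\label{lem:real}
Let $u$ be equivariant and harmonic. In a holomorphic coordinate in which a
side of $T'$ is horizontal, $\Phi\in F$ and $\Psi\in\overline F$ along that
side.
\end{lemma}

\begin{proof}
Call the coordinate $s+it$. Reflection symmetry gives $u_s\in TL$ and
$u_t\in(TL)^\perp=JTL$, so $u_s\pm Ju_t\in TL$. Now $4\Phi=V-iJV$ with
$V=u_s-Ju_t$, and $4\Psi=W+iJW$ with $W=u_s+Ju_t$.
\end{proof}

\begin{lemma}\label{lem:count}
Every equivariant harmonic map $u:\Sigma\to\CP^2$ is weakly conformal. Either
$q_3\equiv0$, or $q_3$ vanishes to order exactly $n-3$ at each of
$p_0,p_1,p_2$ and has no other zeros.
\end{lemma}

\begin{proof}
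The pairing between $F$ and $\overline F$ is real. Along a horizontal side,
$\nabla_\xi\Phi=\nabla_s\Phi$ lies in $F$, because $\Phi$ is holomorphic and
$L$ is totally geodesic. By Lemma~\ref{lem:real}, $q_2$ and $q_3$ are therefore
real on the sides of $T'$.

Suppose that $q_k$ is holomorphic and not identically zero, where $k=2$ or $3$.
Near a vertex, choose $\xi$ so that $T'$ is the sector $0\le\arg\xi\le\pi/n$,
and write $q_k=q(\xi)\,d\xi^k$. Both sides are horizontal in the coordinate
$\log\xi$, so $\xi^kq(\xi)$ is real on both rays. Hence $\ord q_k+k$ is
divisible by $n$, and $\ord q_k\ge n-k$.

Count the zeros of $q_k$ in $T'$ with weight $1$ in the interior, $1/2$ on the
sides, and $1/(2n)$ at the vertices. The surface $\Sigma$ consists of $2n$
reflected copies of $T'$, so the total is
$$
\frac{k(2g-2)}{2n}=\frac{k(n-3)}{2n}.
$$
The vertices alone contribute at least $3(n-k)/(2n)$. For $k=2$ this exceeds
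the total, so $q_2\equiv0$. For $k=3$ it equals the total.
\end{proof}

\section{Energy minimization under a Lagrangian constraint}
\label{sec:minimization}
Let $\mathcal A$ be the set of continuous equivariant maps
$u\in W^{1,2}(\Sigma,\CP^2)$ with $u(p_1)\ne e_0$, and put
$m=\inf_{\mathcal A}E$. By \eqref{eq:vertices}, $\mathcal A$ contains no
constant map.

Smooth maps are dense in $\mathcal A$, both uniformly and in $W^{1,2}$. To see
this, embed $\CP^2$ in the Hermitian matrices, smooth by the heat kernel of the
hyperbolic metric, and apply the nearest-point projection. These operations
are equivariant. They eventually preserve $u(p_1)$, since that value lies in a
finite set.

We shall use the map
$$
\Pi:\C^2\to\CP^2,\qquad \Pi(x,y)=[\sqrt2\,x:e^{-y}:e^{y}].
$$
It is a covering of $\{z_1z_2\ne0\}$, with deck group generated by
$(x,y)\mapsto(-x,y+i\pi)$. Its differential at the origin is an isometry, and
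$K_t\Pi(x,y)=\Pi(x,y+it)$.

\begin{lemma}\label{lem:competitor}
We have $m<3\pi$.
\end{lemma}

\begin{proof}
Define $v$ on $S$ by
$$
v(\zeta)=\Pi(0,\delta\zeta)\quad(s\le0),\qquad
v(\zeta)=\Pi(\sinh\delta s,\,i\delta t)\quad(s\ge0).
$$
This map extends continuously to $T$, satisfies \eqref{eq:sides}, and takes
$p_1$ to $e_1$. It parametrizes conformally a sector of area $\delta/2$ in
$\Lambda$ and a sector of area $\delta$ in $\mathcal R$. Its equivariant
extension thus lies in $\mathcal A$ and has energy $4n\cdot3\delta/2=3\pi$.

If $m=3\pi$, then $v$ is a minimizer. Averaging variations over $G$ shows that
$v$ is weakly harmonic, hence real analytic. This is impossible, because $v$
maps an open set into $\Lambda$ while $v(p_0)\notin\Lambda$.
\end{proof}

The condition $u(p_1)\ne e_0$ is not closed under weak convergence. The
Lagrangian boundary conditions give a lower bound for the energy needed to
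violate it in the limit.

\begin{lemma}\label{lem:corner}
Let $v\in\mathcal A$ be smooth and let $0<r<1$. Suppose that the image of the
circle $\{|\xi|=r\}\subset D_1$ has length at most $1$ and lies within distance
$\varepsilon\le1$ of $e_0$. Then $E(v)\ge2g\pi-c\varepsilon$, where $c$ depends
only on $g$.
\end{lemma}

\begin{proof}
Use polar coordinates to regard the sector $T\cap\{|\xi|\le r\}$ as a rectangle
$R$, one side of which is mapped to $v(p_1)\in\{e_1,e_2\}$. Choose a lift
$Z:R\to S^5$ of $v$ with
$$
Z\in\R^3\ \text{ along }A,\qquad
Z\in\diag(i,e^{-i\delta},e^{i\delta})\,\R^3\ \text{ along }B.
$$
The form $\lambda=\Im\sum_k\overline Z_k\,dZ_k$ satisfies
$d\lambda=2v^*\omega$ and vanishes along $A$ and $B$. Along the collapsed side,
its integral is the change in the argument of $Z_1$ or $Z_2$, which is
$\pm\delta$ modulo $\pi$. Along the circular side, it differs by
$O(\varepsilon)$ from the change in the argument of $Z_0$, which is $\pi/2$
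modulo $\pi$. By Stokes' theorem,
$$
E(v|_R)\ge\Bigl|\int_Rv^*\omega\Bigr|\ge\frac\pi4-\frac\delta2-O(\varepsilon).
$$
The $4n$ images of the sector have disjoint interiors, and
$4n(\pi/4-\delta/2)=2g\pi$.
\end{proof}

\begin{theorem}\label{thm:existence}
There is a smooth harmonic map $u_g\in\mathcal A$ with $E(u_g)=m<3\pi$.
\end{theorem}

\begin{proof}
For $\alpha>1$, minimize the Sacks--Uhlenbeck functional
$$
E_\alpha(v)=\frac12\int_\Sigma\big((1+|dv|^2)^\alpha-1\big)
$$
on $\mathcal A\cap W^{1,2\alpha}$. A minimizer $v_\alpha$ exists because
$W^{1,2\alpha}$ embeds compactly in $C^0$. By symmetric
criticality~\cite{Palais}, it is a critical point among all maps. Density of
smooth maps gives $\limsup_{\alpha\to1}E_\alpha(v_\alpha)\le m$. By
Sacks--Uhlenbeck~\cite{SU}, the maps $v_\alpha$ are smooth for $\alpha$ near
$1$, and a subsequence converges in $C^1$, locally away from finitely many
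points, to a smooth harmonic map $u$. The limit is equivariant and
$E(u)\le m$.

Suppose that $u(p_1)=e_0$. Given $\varepsilon>0$, choose a small circle
$\{|\xi|=r\}$ that avoids the exceptional points and whose image under $u$ has
length less than $1$ and lies within $\varepsilon/2$ of $e_0$. For $\alpha$
near $1$, Lemma~\ref{lem:corner} applies to $v_\alpha$. Letting $\alpha\to1$
and then $\varepsilon\to0$ gives $m\ge2g\pi\ge4\pi$, contrary to
Lemma~\ref{lem:competitor}. Hence $u\in\mathcal A$ and $E(u)=m$.
\end{proof}

Composition with $\iota$ or $K_\pi$ takes minimizers to minimizers. We shall
use this freedom to fix signs.

\section{Complex points and absence of branching}\label{sec:complex-points}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $u=u_g$. After composing with $\iota$ if necessary, $u(p_1)=e_1$. By
Lemma~\ref{lem:count}, $u$ is weakly conformal, so its area is $m<3\pi$. The
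involution $\tau_C$ preserves $\omega$ and reverses the orientation of
$\Sigma$. Hence $\int u^*\omega=0$, which proves (i), and
$$
E'(u)=E''(u)=\frac m2\in\Bigl(0,\frac{3\pi}2\Bigr).
$$
In particular, $u$ is neither holomorphic nor antiholomorphic.

{\bf Step 1.} \emph{The cubic differential is nonzero.}
Otherwise Lemma~\ref{lem:classical} gives a nonconstant holomorphic map
$\Sigma\to\CP^2$ of area less than $3\pi/2$. Such a map has degree one, which
is impossible in positive genus. By Lemma~\ref{lem:count} and
\eqref{eq:orders}, $\Phi$ and $\Psi$ have no zeros outside $\{p_0,p_1,p_2\}$.
At each of these three points their orders $a$ and $b$ satisfy
\begin{equation}\label{eq:budget}
a+b\le n-3=2g-2.
\end{equation}

{\bf Step 2.} \emph{The vertex $p_1$.}
Use the coordinate $\xi$ on $D_1$ and the affine coordinates
$(z_2/z_1,z_0/z_1)$ at $e_1$. The real subspaces $F$ belonging to the rays
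$\arg\xi=0$ and $\arg\xi=\pi/n$ are
$$
\R\oplus\R\qquad\text{and}\qquad e^{i\pi/n}\R\oplus e^{i(g+1)\pi/n}\R.
$$
By Lemma~\ref{lem:real} in the coordinate $\log\xi$, the vector $\xi\Phi$ lies
in these subspaces along the respective rays, and $\xi\Psi$ lies in their
conjugates. Inspecting a nonzero component of each leading coefficient gives
$$
a+1\equiv1\text{ or }g+1,\qquad
b+1\equiv-1\text{ or }-(g+1)\pmod n.
$$
Thus $a\equiv0$ or $g$, and $b\equiv2g-1$ or $g-1$. By \eqref{eq:budget}, first
$b=g-1$ and then $a=0$. So $p_1$ is a regular point, and it is a complex point
of multiplicity $g-1$. The involution $\iota$ is antiholomorphic on $\CP^2$ and
holomorphic on $\Sigma$. It follows that $p_2$ is a regular anticomplex point
of the same multiplicity.

{\bf Step 3.} \emph{The vertex $p_0$.}
In the coordinates $(z_1/z_0,z_2/z_0)$, the two sides of $T'$ at $p_0$ lie in
$\R\oplus\R$ and $e^{-i\pi/n}\R\oplus e^{i\pi/n}\R$. The same argument gives
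$a+1\equiv\pm1$ and $b+1\equiv\pm1$ modulo $n$. By \eqref{eq:budget}, $a=b=0$.

Therefore $u$ is an immersion and (ii) holds. Since $P=Q=g-1$, formula
\eqref{eq:Webster} gives $\chi(N)=0$. This proves (iii).
\end{proof}

\section{Embeddedness in large genus}\label{sec:embedded}
In this section $g\to\infty$, and $c$ denotes constants independent of $g$.

\subsection{Scherk's surface}
Put $\Pi_\delta(x,y)=\Pi(\delta x,\delta y)$. This map intertwines
$\tau_A,\tau_B,\tau_C$ with the Euclidean involutions
$$
r_A(x,y)=(\bar x,\bar y),\qquad
r_B(x,y)=(-\bar x,\bar y+2i),\qquad
r_C(x,y)=(x,2i-y).
$$
They generate a group $\widetilde G$ that does not depend on $g$. It is the
product of the infinite dihedral group $\langle r_A,r_B\rangle$ with the group
generated by $r_Cr_B(x,y)=(-\bar x,-\bar y)$. The kernel of $\widetilde G\to G$
is generated by
\begin{equation}\label{eq:deck}
(r_Br_A)^n:(x,y)\longmapsto(-x,y+2ni),
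\end{equation}
and so coincides with the deck group of $\Pi_\delta$. The translation
$h=(r_Br_A)^2:(x,y)\mapsto(x,y+4i)$ corresponds to $K_{4\delta}$.

The group $\widetilde G$ preserves Scherk's surface
$$
\mathcal S=\Bigl\{\Im x=0,\quad
\sinh\bigl(\tfrac\pi2\Re x\bigr)\sinh\bigl(\tfrac\pi2\Re y\bigr)
=-\cos\bigl(\tfrac\pi2\Im y\bigr)\Bigr\}.
$$
A fundamental domain is parametrized conformally by the strip $S$ through
\begin{equation}\label{eq:Scherk}
X(\zeta)=\bigl(f(\zeta),\,-f(-\bar\zeta)+it\bigr),\qquad
f(\zeta)=\frac2\pi\Re\arsinh e^{\pi\zeta/2}.
\end{equation}
The harmonic function $f$ vanishes on $B$ and has zero normal derivative on $A$
and $C$. It tends to $0$ as $s\to-\infty$, and it is $s+O(1)$ as $s\to+\infty$.

We identify $S$ with this fundamental domain. We extend $X$ to the inclusion
$\mathcal S\to\C^2$, and $s$ to a $\widetilde G$-invariant function on
$\mathcal S$. Derivatives on $\mathcal S$ are measured in the induced metric,
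which is comparable to $|d\zeta|^2$ where $|s|\ge1$.

The surface $\mathcal S$ is connected, properly embedded, and $h$-periodic.
Outside a cylinder about its axis it consists of four graphs, the wings, which
are exponentially asymptotic to the four halves of two orthogonal planes.
Consequently:
\begin{equation}\label{eq:chord}
\parbox{0.82\textwidth}{any two points $a,b\in\mathcal S$ are joined by a path
in $\mathcal S$ of length at most $c\,|X(a)-X(b)|$, along which
$|s|\le\max(|s(a)|,|s(b)|)+c$.}
\end{equation}

Both $\mathcal S$ and $\Sigma\setminus\{p_0,p_1,p_2\}$ are assembled from
copies of $S$. The former is therefore a conformal covering of the latter, with
deck group generated by \eqref{eq:deck}. Let $\tilde u_g:\mathcal S\to\CP^2$ be
the lift of $u_g$. All these maps now have the same domain.

\subsection{Uniform estimates}

\begin{lemma}\label{lem:gradient}
We have $|d\tilde u_g|\le c\delta$ on $\mathcal S$.
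\end{lemma}

\begin{proof}
A unit ball in $\mathcal S$ meets a bounded number of copies of $S$, each
carrying energy less than $3\delta/2$. The small-energy estimate for harmonic
maps~\cite{SU} gives $M_g:=\sup|d\tilde u_g|\le c\sqrt\delta$ for large $g$.

Suppose that $M_g/\delta\to\infty$ along a subsequence. Choose $a_g\in S$ with
$|d\tilde u_g(a_g)|\ge M_g/2$. Write $\tilde u_g$ in normal coordinates
centered at $\tilde u_g(a_g)$ and divide by $M_g$. By elliptic estimates, a
further subsequence converges smoothly on compact sets to a nonconstant weakly
conformal harmonic map $Y$ into $\R^4$ with $|dY|\le1$. Its domain is
$\mathcal S$ if $a_g$ stays bounded. Otherwise it is a flat plane, the limit of
a wing.

In either case $h$ acts on the domain. Since
$\tilde u_g\circ h=K_{4\delta}\circ\tilde u_g$ and $4\delta/M_g\to0$, we have
$Y\circ h=Y$. Thus $Y$ descends to a closed Riemann surface with finitely many
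punctures, which correspond to cylindrical ends. On each end, Fourier expansion
gives $Y=\beta s+\beta'+o(1)$ in $C^1$, with $\beta,\beta'\in\R^4$.
Conformality forces $\beta=0$. Hence $Y$ is bounded and therefore constant, a
contradiction.
\end{proof}

\begin{lemma}\label{lem:position}
For large $g$, the set $u_g(D_1)$ lies within $c\delta$ of $\Lambda$, and
$\dist(u_g(p_*),\Pi(0,0))\le c\delta$.
\end{lemma}

\begin{proof}
The map $r_Br_A$ moves each point $a\in S\cap\{s\le0\}$ a bounded distance in
$\mathcal S$. By Lemma~\ref{lem:gradient}, $\rho=K_\pi K_{2\delta}$ moves
$u_g(a)$ by at most $c\delta$. The same is then true of the involution $K_\pi$,
so $u_g(a)$ lies within $c\delta$ of its fixed set $\Lambda\cup\{e_0\}$. The
half-strip is connected and $u_g(p_1)\in\Lambda$, so the nearby component is
$\Lambda$. This proves the first assertion. The second follows because
$u_g(p_*)\in\ell$, and $\ell$ meets $\Lambda$ orthogonally at $\Pi(0,i\delta)$.
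\end{proof}

The map $\Pi$ is injective on the unit ball. By the last two lemmas, there is a
fixed $\kappa>0$ such that $u_g$ maps $S\cap\{|s|\le\kappa/\delta\}$ into the
image of the ball of radius $1/2$, for all large $g$. On this set write
$u_g=\Pi_\delta\circ X_g$. By \eqref{eq:sides} and injectivity of $\Pi$, the map
$X_g$ takes the sides $A,B,C$ into the fixed sets of $r_A,r_B,r_C$. It
therefore extends to a $\widetilde G$-equivariant map with
$$
X_g:\mathcal S\cap\{|s|\le\kappa/\delta\}\to\C^2,\qquad
\tilde u_g=\Pi_\delta\circ X_g,\qquad |X_g(p_*)|+|dX_g|\le c.
$$
In these coordinates $K_\pi(x,y)=(-x,y)$ and $\iota(x,y)=(-\bar x,-\bar y)$.
Composing $u_g$ with these isometries, we arrange that
\begin{equation}\label{eq:signs}
\Re x\ge0,\quad\Re y\le0\qquad\text{at the point }X_g(0).
\end{equation}

\subsection{The limits}

\begin{lemma}\label{lem:Scherk}
The maps $X_g$ converge to $X$ smoothly on compact subsets of $\mathcal S$.
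Moreover, if $s_g>0$ and $\delta s_g\to0$, then
$$
\sup_{|s|\le s_g}|dX_g-dX|\longrightarrow0.
$$
\end{lemma}

\begin{proof}
By equivariance it suffices to work near points $a_g\in S$ with
$\delta s(a_g)\to0$. Near $X_g(a_g)$, the pullback of the Fubini--Study metric
by $\Pi_\delta$, multiplied by $\delta^{-2}$, converges smoothly to the
Euclidean metric. After subtracting constants if $a_g$ diverges, a subsequence
of $X_g$ therefore converges near $a_g$ to a weakly conformal harmonic map
$(x,y)$ with bounded gradient. Equivariance imposes the following homogeneous
Dirichlet (D) and Neumann (N) conditions:
$$
\begin{array}{c|cccc}
 &\Re x&\Im x&\Re y&\Im y-t\\ \hline
A&\mathrm N&\mathrm D&\mathrm N&\mathrm D\\
B&\mathrm D&\mathrm N&\mathrm N&\mathrm D\\
C&\mathrm N&\mathrm N&\mathrm D&\mathrm D
\end{array}
$$
We apply Fourier expansion to each of these four harmonic functions. On a
half-strip with a Dirichlet condition on at least one side, the function decays
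exponentially. With Neumann conditions on both sides, it is affine in $s$ up to
an exponentially decaying term. On a full strip it is zero in the first case
and affine in $s$ in the second.

\emph{Bounded base points.}
Subtract suitable multiples of $f(\zeta)$ from $\Re x$ and of $f(-\bar\zeta)$
from $\Re y$. All four functions are then bounded on $S$ and vanish on one of
its sides. The maximum principle gives
$$
(x,y)=\bigl(c_0f(\zeta),\,-c_1f(-\bar\zeta)+it\bigr)
$$
with real constants $c_0,c_1$. Conformality as $s\to\pm\infty$ gives
$c_0^2=c_1^2=1$, and \eqref{eq:signs} gives $c_0=c_1=1$. The limit is $X$,
which proves the first assertion.

\emph{Divergent base points.}
If $s(a_g)\to+\infty$, the limit is defined on a full strip with sides of types
$A$ and $C$. By conformality it is $(\pm s,it)$, up to a translation. Hence,
given $\varepsilon>0$, there is $s_0$ such that, for all large $g$, the
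differential $dX_g$ is within $\varepsilon$ of $(ds,i\,dt)$ or of $(-ds,i\,dt)$
at every point of $S\cap\{s_0\le s\le s_g\}$. This set is connected, so for
small $\varepsilon$ the sign is constant on it. Enlarging $s_0$ if necessary,
the first assertion shows that the sign is positive at $s=s_0$. Since
$dX\to(ds,i\,dt)$ as $s\to+\infty$, the required estimate holds for $s\ge0$.
The case $s\le0$ is the same, with limits $(0,\pm s+it)$.
\end{proof}

\begin{lemma}\label{lem:disks}
Every subsequence of $(u_g)$ has a further subsequence that converges smoothly,
on compact subsets of each disk $D_k$, to an embedding $U_k$. The image of
$U_0$ is $\mathcal R\setminus\Gamma$. The images of $U_1$ and $U_2$ are the two
components of $\Lambda\setminus\Gamma$.
\end{lemma}

\begin{proof}
We identify $D_0$ and $D_1$ with the unit disk by $\eta$ and $\xi$.
Lemma~\ref{lem:gradient} bounds the derivatives of $u_g$ in these coordinates
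on compact subsets of the punctured disk. A subsequence converges there to
weakly conformal harmonic maps $U_0$ and $U_1$. Passing to the limit in the
rotational symmetry gives
$$
U_0(e^{-it}\eta)=K_tU_0(\eta),\qquad U_1(e^{2it}\xi)=K_tU_1(\xi)
\qquad(t\in\R).
$$
By Lemmas~\ref{lem:gradient} and~\ref{lem:position}, both maps extend
continuously to the unit circle, with $U_0(1)=U_1(1)=\Pi(0,0)$.

The map $U_1$ takes values in $\Lambda$, so it is holomorphic or
antiholomorphic. On the unit circle its coordinate $z_2/z_1$ equals $\xi$.
Hence $z_2/z_1$ is either $\xi$ or $1/\bar\xi$ throughout. In both cases $U_1$
parametrizes a component of $\Lambda\setminus\Gamma$, and $U_2=\iota U_1\iota$
parametrizes the other.

For real $\eta>0$, the point $u_g(\eta)$ lies in $L_A$ and within $c\delta$ of
$\ell$. In the limit it lies on the geodesic $L_A\cap\{z_1=z_2\}$. Thus
$$
U_0(e^{-\sigma-it})=K_t\bigl[\sqrt2\sin\psi(\sigma):\cos\psi(\sigma):
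\cos\psi(\sigma)\bigr],\qquad\psi(0)=0.
$$
Conformality reads $\psi'^2=\cos^2\psi$, so $\tan\psi=\pm\sinh\sigma$.
Equivalently,
$$
U_0(\eta)=\bigl[\pm(1-|\eta|^2)/\sqrt2:\eta:\bar\eta\bigr].
$$
This is an embedding of the whole open disk onto $\mathcal R\setminus\Gamma$.

The three limits have total energy $2\pi+\pi/2+\pi/2=3\pi$, while
$E(u_g)<3\pi$. Hence no energy concentrates at the centers of the disks. By the
small-energy estimate, the convergence is smooth there as well.
\end{proof}

\subsection{Embeddedness}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
Consider a sequence of points $a_g\in\Sigma$, and pass to a subsequence as in
Lemma~\ref{lem:disks}. After a further subsequence, one of two cases occurs.
\begin{enumerate}[label=(\alph*)]
\item The points $a_g$ converge inside one of the disks $D_k$. Their images
then converge to a point of $U_k(D_k)$.
\item We have $\delta s(a_g)\to0$. Their images then approach $\Gamma$, by
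Lemmas~\ref{lem:gradient} and~\ref{lem:position}.
\end{enumerate}

Suppose that $u_g(a_g)=u_g(b_g)$ with $a_g\ne b_g$ for infinitely many $g$. The
sets $U_0(D_0)$, $U_1(D_1)$, $U_2(D_2)$, and $\Gamma$ are pairwise disjoint.
Along a subsequence, therefore, either both sequences converge inside the same
disk, or both satisfy (b). The first possibility contradicts $C^1$ convergence
to the embedding $U_k$.

In the second, lift the points to $\mathcal S$. The deck group of $\Pi_\delta$
is generated by \eqref{eq:deck}, and $X_g$ is equivariant. We can therefore
choose lifts $a\ne b$, depending on $g$, with $X_g(a)=X_g(b)$. Join them by a
path as in \eqref{eq:chord}. Along it $|s|\le s_g$, where $\delta s_g\to0$.
Integrating $dX-dX_g$ along the path gives
$$
|X(a)-X(b)|\le c\,|X(a)-X(b)|\sup_{|s|\le s_g}|dX_g-dX|.
$$
Since $X(a)\ne X(b)$, this contradicts Lemma~\ref{lem:Scherk}.

Thus the immersion $u_g$ is injective for all large $g$. Its image has the
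properties stated in Theorem~\ref{thm:A} by Theorem~\ref{thm:B}; it is not
Lagrangian because it has a complex point.

Lemma~\ref{lem:disks} and the dichotomy (a), (b) show that the areas tend to
$3\pi$. They also give smooth multiplicity-one convergence to
$\Lambda\cup\mathcal R$ away from $\Gamma$. The last assertion of
Theorem~\ref{thm:C} follows from Lemma~\ref{lem:Scherk} and \eqref{eq:chord},
since $\delta^{-1}=2(2g+1)/\pi$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The Clifford torus}
The group $G$ is also defined for $g=1$, that is, for $n=3$. Let
$\nu=e^{2\pi i/3}$. The surface
$$
\Bigl\{\Bigl[\,\sum_la_l:\sum_l\nu^la_l:-\sum_l\nu^{-l}a_l\Bigr]:
|a_l|=1,\ l\in\Z/3\Z\Bigr\}
$$
is a unitary image of the Clifford torus. It contains $e_0,e_1,e_2$. It is
invariant under $\tau_A$, $K_{2\pi/3}$, and $[z]\mapsto[z_0:-z_2:-z_1]$, which
generate $G$. Its area is $4\pi^2/(3\sqrt3)<3\pi$, and it has no complex or
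anticomplex points. It therefore plays the role of $u_g$ in genus one, where
the multiplicity $g-1$ in Theorem~\ref{thm:B}(ii) is zero.

\subsection{Necessity of the complex side}
The zero count uses only the three Lagrangian sides of $T'$, but the
minimization also needs $\tau_C$. Consider maps that are equivariant only under
$\langle\tau_A,\tau_B\rangle$ and satisfy $u(p_k)=e_k$ for $k=0,1,2$. Let
$\phi$ be a smooth function on $[0,1]$ with $\phi=1$ near $0$ and $\phi=0$ near
$1$, and put $\xi'=\xi\circ\iota$ on $D_2$. Define
$$
u=[\varepsilon\phi(|\eta|):\eta:0]\ \text{ on }D_0,\qquad
u=[0:\bar\xi':\varepsilon\phi(|\xi'|)]\ \text{ on }D_2,
$$
and $u=e_1$ elsewhere. These maps belong to the larger class, and their
energies tend to $2\pi$ as $\varepsilon\to0$. They degenerate to two complex
lines with opposite orientations. By Theorem~\ref{thm:C}, the maps $u_g$ are
not minimizing in this larger class when $g$ is large.

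\end{document}
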